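\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title[Global smooth solution to the Ladyzhenskaya equations]{Global smooth solution to the three dimensional Ladyzhenskaya equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q35, 35B65, 76A05, 76D03}

\begin{abstract}
We consider incompressible flows on $\T^3$ whose viscosity grows like the power $p-2$ of the strain rate. For $11/5\le p\le 5/2$ and smooth data of any size, we prove that the velocity gradient is H\"older continuous for all positive times, and that the solution is $C^\infty$ if the viscosity law is smooth. Stationary Stokes flows are shown to be $C^{1,\beta}$ for $2\le p\le 5/2$. We freeze the viscosity in space and in time, as Bian and Xiao did for a temperature-dependent viscosity. Since no continuity of the viscosity is known beforehand, the freezing error is absorbed by weighted inequalities with explicit constants.
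\end{abstract}

\maketitle

\section{Introduction}
A fluid is called shear thickening if its viscosity increases with the rate at which it is deformed. Dense suspensions behave in this way, and laws of the same form serve as eddy viscosities in the simulation of turbulence. The physical background can be found in \cite{MR, Smag}.

This paper deals with the following system, proposed by Ladyzhenskaya \cite{Lad} as a substitute for the Navier--Stokes equations at large velocity gradients:
\begin{align}\label{1.1}
\begin{cases}
&\partial_t u+u\cdot\nabla u-\divv\big(\mu(|\D(u)|)\D(u)\big)+\nabla P=f,\\
&\divv u=0.
\end{cases}
\end{align}
Here $u$ is the velocity, $P$ the pressure, $f$ a given force, and $\D(u)=\frac12(\nabla u+\nabla^Tu)$ the strain rate, measured in the Frobenius norm. The standard viscosity laws are
\begin{equation}\label{1.2}
\mu(s)=\mu_1(1+s^2)^{\frac{p-2}2}\quad\text{and}\quad \mu(s)=\mu_0+\mu_1s^{p-2},\qquad \mu_0,\mu_1>0.
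\end{equation}
We work on $\T^3=\R^3/2\pi\mathbb{Z}^3$ with the data
\begin{equation}\label{1.3}
u|_{t=0}=u_0\in C^\infty(\T^3),\quad \divv u_0=0,\quad f\in C^\infty(\T^3\times[0,\infty)).
\end{equation}
All velocities, pressures and forces on $\T^3$ have zero spatial mean.

For $p=2$, \eqref{1.1} is the Navier--Stokes system. Ladyzhenskaya \cite{Lad} and Lions \cite{Lions} showed that a sufficiently fast growth of the viscosity gives a well-posed problem: in three dimensions the monotonicity method yields weak solutions for $p\ge 11/5$, which are unique for $p\ge 5/2$. For periodic flows with regular data, unique global strong solutions exist for all $p\ge11/5$, by M\'alek--Ne\v{c}as--R\r{u}\v{z}i\v{c}ka \cite{MNR} and Bellout--Bloom--Ne\v{c}as \cite{BBN}. Bounded domains are treated in \cite{BKR, BKP}. These solutions have square integrable second derivatives. Because the system is quasilinear, this does not make them smooth. The usual bootstrap starts only when $\D(u)$, and with it the viscosity, is known to be continuous.

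In two dimensions the space $H^1$ only just fails to embed into the continuous functions, so that an arbitrarily small gain of integrability is enough. Following the work of Ne\v{c}as--\v{S}ver\'ak \cite{NS} on parabolic systems, H\"older continuity of the velocity gradient was proved in this way by Seregin \cite{Ser1}, Kaplick\'y--M\'alek--Star\'a \cite{KMS} and Kaplick\'y \cite{Kap}.

In three dimensions half a derivative is missing. Regular solutions exist for a short time, see Bothe--Pr\"uss \cite{BP}. For large data there are partial regularity theorems, see Seregin \cite{Ser2} and, for stationary flows, Fuchs--Seregin \cite{FS}. To our knowledge, the question whether the strong solutions of \eqref{1.1}--\eqref{1.3} can develop singularities has remained open for every $p\ge 11/5$. We show that they cannot if $11/5\le p\le5/2$.

Our starting point is the treatment of a temperature-dependent viscosity by Bian--Xiao \cite{BX}, which follows Danchin \cite{Danchin}. They localize the Stokes system, freeze the viscosity first in space and then in time, and absorb the error while keeping track of the constants. In \cite{BX} the error is small because the temperature is H\"older continuous. Here continuity is what has to be proved. Instead we freeze in space at a point where the strain rate is nearly maximal. The error is then a Lipschitz function of moderate slope plus a function of very small amplitude, and both parts can be absorbed by a Stokes estimate with explicit constants. Freezing in time leads to a one dimensional Hardy inequality, which bounds $\partial_tu$ in $L^\infty_t(H^\gamma)$ with $\gamma>1/2$.

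We assume throughout that $\mu\in C([0,\infty))\cap C^1((0,\infty))$ and
\begin{equation}\label{1.4}
\mu(0)>0,\qquad 0\le s\mu'(s)\le\tfrac12\mu(s)\quad\forall~s>0.
\end{equation}
For the evolution problem we also require, for some $\underline\mu>0$,
\begin{equation}\label{1.5}
\mu(s)\ge\underline\mu\,(1+s)^{\frac15}\quad\forall~s\ge0.
\end{equation}
The law $\mu$ is called \emph{smooth} if $D\mapsto\mu(|D|)$ is $C^\infty$. Along with \eqref{1.1} we consider the stationary system
\begin{equation}\label{1.6}
-\divv\big(\mu(|\D(u)|)\D(u)\big)+\nabla P=F,\qquad\divv u=0.
\end{equation}

\begin{definition}
A \emph{weak solution} of \eqref{1.6} is a distributional solution $u\in H^1(\T^3)$ with $\mu(|\D(u)|)|\D(u)|^2\in L^1$. A \emph{global strong solution} of \eqref{1.1}, \eqref{1.3} is a distributional solution which belongs to $L^\infty(0,T;H^2)\cap W^{1,\infty}(0,T;L^2)$ for all $T<\infty$.
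\end{definition}

Our first result concerns stationary flows.

\begin{theorem}\label{stationary}
Assume \eqref{1.4}, and let $\|F\|_{L^q(\T^3)}\le N$ with $\frac{150}{47}<q<\infty$. Then \eqref{1.6} has a unique weak solution, and
\begin{equation}\label{1.7}
\|\D(u)\|_{L^\infty}\le M_0:=\frac{C_0N}{\mu(0)},\qquad \|\D(u)\|_{C^\beta}\le CM_0.
\end{equation}
Here $C_0\ge1$ depends only on $q$, while $\beta\in(0,1)$ and $C$ depend only on $q$ and on an upper bound for $\mu(M_0)/\mu(0)$.
\end{theorem}

The second one is the main result.

\begin{theorem}\label{global}
Assume \eqref{1.4} and \eqref{1.5}. For any data \eqref{1.3}, system \eqref{1.1} has a unique global strong solution, and $\nabla u$ is H\"older continuous on $\T^3\times[\sigma,T]$ for all $0<\sigma<T<\infty$. If the law $\mu$ is smooth, then $u,P\in C^\infty(\T^3\times[0,\infty))$.
\end{theorem}

\begin{remark}
We add three comments on these theorems.
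\begin{enumerate}
\item Both laws in \eqref{1.2} satisfy \eqref{1.4} for $2\le p\le5/2$ and \eqref{1.5} for $p\ge11/5$, and the first one is smooth. There is no restriction on $\mu_0$, $\mu_1$ or the size of the data. For these laws the new assertion is the regularity; existence and uniqueness are classical.

\item The bound $p\le5/2$ comes from the numerical constants in our proof, and we do not expect it to be optimal. The range $p>5/2$, which contains Smagorinsky's exponent $p=3$, is not settled here. Neither are the degenerate case $\mu(0)=0$ and the no-slip problem.

\item The plan of first improving $\partial_tu$ and then using elliptic theory at each time is that of \cite{NS}. For other fractional estimates of time derivatives see Frehse--Schwarzacher \cite{FSch}. Power weights with explicit constants go back to Cordes \cite{Cordes} and Koshelev \cite{Kosh}. Their results need a bound on the ratio of the ellipticity constants, whereas this ratio is unbounded in our problem. The alternative in the proof of Proposition \ref{prop4.2} is modelled on the theory of the $p$-Laplacian \cite{DiB}.
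\end{enumerate}
\end{remark}

The paper is arranged as follows. Section 2 collects the properties of the stress and states the weighted Stokes estimate. Section 3 gives local existence and a continuation criterion. Theorem \ref{stationary} is proved in Section 4 and Theorem \ref{global} in Section 5. The appendix contains the proof of the weighted Stokes estimate.

\section{The linear estimates}
\subsection{Linearized stress}
Let $\M$ be the space of symmetric trace-free $3\times3$ matrices. For $A,D\in\M$ we set
\begin{gather*}
S(D)=\mu(|D|)D,\qquad V(D)=\sqrt{\mu(|D|)}\,D,\qquad \Phi(D)=\int_0^{|D|}r\mu(r)\,dr,\\
\Phi(D|A)=\Phi(D)-\Phi(A)-S(A):(D-A).
\end{gather*}
When a velocity $u$ is given, $D$, $S$ and $V$ stand for $\D(u)$, $S(\D(u))$ and $V(\D(u))$. Condition \eqref{1.4} is preserved if $\mu(s)$ is replaced by $\mu(Ms)/\mu(M)$ with $M>0$.

We shall prove all estimates for smooth laws. A general law is approximated by
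\begin{equation}\label{2.1}
\mu_\epsilon(s)=\int\mu\big(e^r\sqrt{s^2+\epsilon^2}\big)\rho_\epsilon(r)\,dr,
\end{equation}
where $\rho_\epsilon\ge0$ is a mollifier supported in $(0,\epsilon)$. These laws are smooth and satisfy \eqref{1.4}. Moreover $\mu_\epsilon\ge\mu$, and $\mu_\epsilon\to\mu$ locally uniformly.

\begin{lemma}\label{lemma2.1}
Let $\mu$ be a smooth law satisfying \eqref{1.4}.
\begin{enumerate}[i)]
\item $S'(D)$ is symmetric, with eigenvalues in $[\mu(|D|),\frac32\mu(|D|)]$. For $A,D,H\in\M$,
\begin{equation}\label{2.2}
|V'(D)H|^2\le\tfrac{25}{24}\,S'(D)H:H,\qquad |V(D)-V(A)|\ge\sqrt{\mu(0)}\,|D-A|.
\end{equation}
\item For $A,D\in\M$,
\begin{equation}\label{2.3}
0\le\Phi(D|A)\le\tfrac23|V(D)-V(A)|^2.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\iota=|D|\mu'/\mu\in[0,\frac12]$. On the line spanned by $D$, the maps $S'(D)$ and $V'(D)$ are multiplication by $(1+\iota)\mu$ and $(1+\frac\iota2)\sqrt\mu$. On its orthogonal complement they are multiplication by $\mu$ and $\sqrt\mu$. Since $(1+\frac\iota2)^2\le\frac{25}{24}(1+\iota)$, this proves i) and the convexity of $\Phi$.

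For ii), let $s(v)$ be the inverse function of $v=s\sqrt{\mu(s)}$. Then $\vartheta(v):=vs'(v)/s(v)$ lies in $[\frac45,1]$, and $\Phi(D)=\int_0^v\vartheta(y)y\,dy$ with $v=|V(D)|$. This settles the case $A=0$. Otherwise we rescale so that $|A|=1$ and $\mu(1)=1$. Then $s(v)$ lies between $v$ and $v^{4/5}$. If $c$ is the cosine of the angle between $A$ and $D$, then
\[
\Phi(D|A)=\int_1^v\vartheta(y)y\,dy+1-c\,s(v),\qquad |V(D)-V(A)|^2=v^2+1-2cv.
\]
Both expressions are affine in $c$, so it suffices to take $c=\pm1$.

Let $c=-1$. If $v\ge1$, then $\Phi(D|A)\le\frac12(v^2-1)+1+v=\frac12(1+v)^2$. If $v\le 1$, Young's inequality gives $v^{4/5}\le\frac43v+\frac15(\frac35)^4\le\frac43v+\frac1{15}$, and hence
\[
\Phi(D|A)\le\tfrac35+\tfrac25v^2+v^{4/5}\le\tfrac23(1+v)^2.
\]

Let $c=1$. If $v\le\frac14$, then $\Phi(D|A)\le1-v-\frac25(1-v^2)\le\frac23(1-v)^2$. For $v\ge\frac14$ we use
\[
\Phi(D|A)=\int_1^v\vartheta(y)\Big(y-\frac{s(y)}y\Big)dy\le\int_1^v\big(y-y^{-1/5}\big)\,dy.
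\]
For $v\ge1$ the last integral is at most $\frac35(v-1)^2$. For $\frac14\le v\le1$, let $g(v)$ be $\frac23(1-v)^2$ minus this integral. The function $g'(v)=v^{-1/5}+\frac v3-\frac43$ is convex and vanishes at $1$, so on $(0,1)$ it can only change sign from positive to negative. Thus $g$ attains its minimum over $[\frac14,1]$ at an endpoint. Finally $g(1)=0$ and $g(\frac14)=\frac54\,4^{-4/5}-\frac{13}{32}>0$.
\end{proof}

\subsection{Stokes equation with frozen viscosity}
From now on,
\[
\alpha=0.06,\qquad \omega(x)=|x|^{-1-2\alpha},\qquad \|g\|_\omega^2=\int_{\R^3}|g|^2\omega\,dx,
\]
and $\nabla_\tau=\nabla-\frac x{|x|}\partial_r$ is the part of the gradient tangent to the spheres $|x|=r$. The condition $q>\frac{150}{47}$ means $1-\frac3q>\alpha$. By H\"older's inequality it implies
\begin{equation}\label{2.4}
\|g1_{B_1}\|_\omega\le C\|g\|_{L^q(B_1)}.
\end{equation}
The next theorem is our main linear tool.

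\begin{theorem}\label{thm2.2}
Let $Z,\Sigma:\R^3\to\M$ be smooth and bounded, with $Z(0)=\Sigma(0)=0$ and $\|\nabla Z\|_\omega+\|\nabla\Sigma\|_\omega<\infty$. Suppose that $Z=\D(v)$ with $\divv v=0$, and that $\divv\Sigma$ is a gradient. Then for every decomposition $Z-\Sigma=X_1+X_2$,
\begin{equation}\label{2.5}
\int_{\R^3}\nabla\Sigma:\nabla Z\ \omega\,dx\le\frac43\|\nabla_\tau X_1\|_\omega^2+\frac1{32}\|\nabla_\tau\Sigma\|_\omega^2+170\Big\|\frac{X_2}{|x|}\Big\|_\omega^2.
\end{equation}
\end{theorem}

\begin{remark}
In the application, $\Sigma$ is the true stress and $Z$ is the stress computed with a frozen viscosity, so that $Z-\Sigma$ is the freezing error. It matters that $X_2$ is not differentiated, and that no radial derivative occurs on the right-hand side of \eqref{2.5}.
\end{remark}

\section{Existence on a small time interval}
This section is standard, and the law $\mu$ is assumed to be smooth. We begin with an interpolation inequality.

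\begin{lemma}\label{lemma3.1}
Let $0<\beta<1$, and let $a$ be a multi-index of length $k\ge2$. For smooth $D:\T^3\to\M$,
\[
\|\partial^aS(D)-S'(D)\partial^aD\|_{L^2}\le C\|D\|_{H^{k-\beta/k}},
\]
where $C$ depends on $k$, $\beta$, $\mu$ and an upper bound for $\|D\|_{C^\beta}$.
\end{lemma}
\begin{proof}
The difference is a sum of terms $S^{(m)}(D)(\partial^{a_1}D,\dots,\partial^{a_m}D)$ with $1\le|a_i|\le k-1$ and $\sum|a_i|=k$. By H\"older's inequality it suffices to show that
\[
\|\nabla^jD\|_{L^{2k/j}}\le C\|D\|_{C^\beta}^{1-j/k}\|D\|_{H^{k-\beta/k}}^{j/k},\qquad1\le j\le k-1.
\]
Interpolation between $L^\infty$ and $L^2$ gives this bound for the $n$-th dyadic block of $D$, with the extra factor $2^{-n\beta(1-j/k-j/k^2)}$. These factors are summable.
\end{proof}

\begin{proposition}\label{prop3.2}
Under \eqref{1.4}, problem \eqref{1.1}, \eqref{1.3} has a smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\sup_{t<T^*}\|\D(u)(t)\|_{C^\beta}=\infty$ for every $\beta\in(0,1)$.
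\end{proposition}
\begin{proof}
Apply $\partial^a$ with $|a|=k\ge3$ to \eqref{1.1} and test with $\partial^au$. The principal term is at least $\mu(0)\|\partial^aD\|_{L^2}^2$. The convective term is bounded by $C\|\nabla u\|_{L^\infty}\|u\|_{H^k}^2$, and $\|\nabla u\|_{C^\beta}\le C\|D\|_{C^\beta}$. By Lemma \ref{lemma3.1}, interpolation and Young's inequality,
\begin{equation}\label{3.1}
\frac d{dt}\|\nabla^ku\|_{L^2}^2\le C_k\big(\|D\|_{C^\beta}\big)\big(1+\|\nabla^ku\|_{L^2}^2\big)
\end{equation}
on bounded time intervals. The same holds for the Fourier--Galerkin approximations. As $H^3\hookrightarrow C^{1,1/2}$, the case $k=3$ bounds them on a common time interval, on which \eqref{3.1} then bounds all higher norms. This gives a smooth local solution. By \eqref{3.1} it can be continued as long as $\|D\|_{C^\beta}$ stays bounded.
\end{proof}

Uniqueness holds in the class of strong solutions, for any law satisfying \eqref{1.4}. Indeed, by the monotonicity of $S$ the difference $z$ of two solutions satisfies
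\begin{equation}\label{3.2}
\frac d{dt}\|z\|_{L^2}^2+\mu(0)\|\nabla z\|_{L^2}^2\le2\|\nabla u\|_{L^2}\|z\|_{L^4}^2\le\frac{\mu(0)}2\|\nabla z\|_{L^2}^2+C\|\nabla u\|_{L^2}^4\|z\|_{L^2}^2.
\end{equation}

\section{Regularity for the stationary problem}
We first obtain a modulus of continuity at the points where the strain rate is nearly maximal.

\begin{proposition}\label{prop4.1}
Let $\mu$ be a smooth law satisfying \eqref{1.4}, let $q>\frac{150}{47}$, and let $(u,P)$ be a smooth solution of \eqref{1.6} near the closure of $B=B_R(x_0)$. Suppose that for some $M,K>0$,
\begin{gather*}
\sup_B|D|\le M,\qquad |D(x_0)|\ge0.99M,\\
R^{-\frac12}\|\nabla D\|_{L^2(B)}\le KM,\qquad R^{1-\frac3q}\|F\|_{L^q(B)}\le KM\mu(0).
\end{gather*}
Then, with $C$ depending only on $K$ and $q$,
\begin{equation}\label{4.1}
\frac1{|B_r|}\int_{B_r(x_0)}|V-V(x_0)|^2dx\le CM^2\mu(M)\Big(\frac rR\Big)^{2\alpha},\qquad0<r\le\frac R2.
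\end{equation}
\end{proposition}
\begin{proof}
Replace $u$ by $u(x_0+Rx)/(RM)$ and $\mu(s)$ by $\mu(Ms)/\mu(M)$. The hypotheses then hold with $x_0=0$, $R=M=1$, $\mu(1)=1$ and the same $K$. By \eqref{1.4},
\begin{equation}\label{4.2}
s^{\frac12}\le\mu(s)\le1\qquad\text{for }0\le s\le1.
\end{equation}
Write
\[
I=\int_{B_{1/2}}\nabla S:\nabla D\ \omega\,dx=I_r+I_\tau,
\]
where $I_r\ge0$ contains the radial derivatives and $I_\tau\ge0$ the tangential ones. The integral is finite because $u$ is smooth. On each ray the Cauchy--Schwarz inequality gives, for $|e|=1$ and $r\le\frac12$,
\begin{equation}\label{4.3}
|V(re)-V(0)|^2\le\frac{r^{2\alpha}}{2\alpha}H(e),\qquad H(e):=\int_0^{1/2}|\partial_rV(\rho e)|^2\rho^{1-2\alpha}d\rho.
\end{equation}
By \eqref{2.2}, $\int_{\mathbb S^2}H\,de\le\frac{25}{24}I_r$. It is therefore enough to prove $I\le C$.

\textbf{Step 1: Freezing the viscosity.} We freeze $\mu=\mu(|D|)$ at the value $\frac23$ and split the error as $\frac23D-S=Y_1+Y_2$, where
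\[
Y_1=\min\big\{\tfrac23-\mu,\ \tfrac23\sqrt\mu\big\}D,\qquad Y_2=\big(\tfrac23-\mu-\tfrac23\sqrt\mu\big)_+D.
\]
Let $z_0=(\sqrt7-1)/3$ be the positive zero of $\frac23-z^2-\frac23z$. Then $z_0^2>0.3$ and $z_0^5<0.05$. We claim that for every directional derivative $\partial$,
\begin{equation}\label{4.4}
\tfrac43|\partial Y_1|^2+\tfrac1{32}|\partial S|^2\le0.665\ \partial S:\partial D\qquad\text{a.e. in }B_1.
\end{equation}

Where $\sqrt\mu\ge z_0$, we have $Y_1=\frac23D-S$, and the eigenvalues $m$ of $S'(D)$ lie in $[0.3,1.5]$. So we need
\[
\tfrac43(\tfrac23-m)^2+\tfrac1{32}m^2\le0.665\,m.
\]
By convexity it suffices to check the endpoints. There the left-hand side is less than $0.183$ and $0.9963$, while the right-hand side equals $0.1995$ and $0.9975$.

Where $\sqrt\mu<z_0$, we have $Y_1=\frac23V$. Then \eqref{4.4} follows from Lemma \ref{lemma2.1}, because $\frac43\cdot\frac49\cdot\frac{25}{24}+\frac1{32}\cdot\frac32<0.665$.

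\textbf{Step 2: The region of low viscosity.} Put $z=\sqrt\mu$. By \eqref{4.2}, $|D|\le z^4$. Hence
\[
|Y_2|\le\max_{z\ge0}z^4\big(\tfrac23-\tfrac23z-z^2\big)=\big(\tfrac49\big)^4\cdot\tfrac{14}{81}<0.0068,
\]
and $|V|\le z_0^5<0.05$ wherever $Y_2\ne0$. On the other hand, at the origin $|V|\ge0.99^{5/4}\ge0.9875$. If $Y_2(re)\neq0$ for some $r\le\frac12$, then \eqref{4.3} gives
\[
r^{-2\alpha}\le\frac{H(e)}{2\alpha\,(0.9375)^2}.
\]
Since $\int_r^\infty\rho^{-1-2\alpha}d\rho=r^{-2\alpha}/(2\alpha)$, integrating along each ray from the infimum of such $r$, and then over $e$, we find
\begin{equation}\label{4.5}
170\int_{B_{1/2}}\frac{|Y_2|^2}{|x|^2}\,\omega\,dx\le\frac{170\,(0.0068)^2}{(0.12)^2(0.9375)^2}\cdot\frac{25}{24}\,I_r\le0.65\,I_r.
\end{equation}

\textbf{Step 3: Localization.} Subtract a rigid motion from $u$ and a constant from $P$. Korn's inequality and the usual duality estimate for the pressure (see \cite[Chapter III]{Galdi}) give
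\[
\|u\|_{H^2(B_1)}\le C\|D\|_{H^1(B_1)}\le C,\qquad \|P\|_{L^2(B_1)}\le C\big(\|S\|_{L^2(B_1)}+\|F\|_{L^2(B_1)}\big)\le C.
\]
Fix $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{2/3}$. Subtract from $\chi u$ the Bogovski\u{\i} solution of $\divv b=u\cdot\nabla\chi$ in the annulus $\frac12<|x|<1$. This gives a divergence-free field $v\in C_c^\infty(B_1)$ with $v=u$ on $B_{1/2}$ and $\|v\|_{H^2}\le C$. We set
\[
Z=\tfrac23\big(\D(v)-D|_{x=0}\big).
\]

Next, $\divv(\chi S)=\nabla(\chi P)+g_1+g_2$, where $g_1=-\chi F$ and $g_2=S\nabla\chi-P\nabla\chi$. Let $v_i$ be the decaying solution of $-\Delta v_i+\nabla P_i=g_i$, $\divv v_i=0$ in $\R^3$, and let $E_i=2\D(v_i)$. Then $E_i$ is smooth and bounded, $\divv E_i=\nabla P_i-g_i$, and $\nabla E_i$ is a Calder\'on--Zygmund transform of $g_i$. Such transforms are bounded on $L^2(|x|^a dx)$ for $|a|<3$, see \cite{Stein}. Using \eqref{2.4} and the fact that $g_2=0$ on $B_{2/3}$, we get
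\begin{equation}\label{4.6}
\|\nabla E_1\|_\omega\le C\mu(0)\le C,\qquad \|\nabla E_2\|_\omega+\|\nabla E_2\|_{L^\infty(B_{1/2})}\le C.
\end{equation}
Let $\Sigma$ be $\chi S+E_1+E_2$ minus its value at the origin. The pair $(Z,\Sigma)$ satisfies the hypotheses of Theorem \ref{thm2.2}.

\textbf{Step 4: Absorption.} We apply \eqref{2.5} with $X_2=Y_21_{B_{1/2}}$. The jump across $|x|=\frac12$ does not affect tangential derivatives. Since $|\nabla S|\le\frac32|\nabla D|$, the region $|x|>\frac12$ contributes at most $C$, in absolute value, to each term of \eqref{2.5}.

In $B_{1/2}$ we have, up to additive constants,
\[
Z=\tfrac23D,\qquad\Sigma=S+E_1+E_2,\qquad X_1=Y_1-E_1-E_2.
\]
As $\mu(0)|\nabla D|^2\le\nabla S:\nabla D$ and $\omega\in L^2(B_1)$, \eqref{4.6} yields
\[
\int_{B_{1/2}}\big(|\nabla E_1|+|\nabla E_2|\big)|\nabla D|\,\omega\,dx\le C\sqrt I+C\|\nabla D\|_{L^2(B_1)}\le C\sqrt I+C.
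\]
Thus the left-hand side of \eqref{2.5} is at least $\frac23I-C\sqrt I-C$. By \eqref{4.4}--\eqref{4.6}, the right-hand side is at most $0.665I_\tau+0.65I_r+C\sqrt I+C$. Since $0.665<\frac23$, we conclude that $I\le C$.
\end{proof}

\begin{proposition}\label{prop4.2}
The estimates \eqref{1.7} hold if $\mu$, $F$ and $u$ are smooth.
\end{proposition}
\begin{proof}
\textbf{Step 1: Boundedness.} Testing \eqref{1.6} with $-\Delta u$ gives
\begin{equation}\label{4.7}
\mu(0)\|\nabla D\|_{L^2}\le\sqrt2\,\|F\|_{L^2}.
\end{equation}
Let $M=\|D\|_{L^\infty}=|D(x_0)|$. We may assume $M>N/\mu(0)$. Then Proposition \ref{prop4.1} applies with $R=1$ and $K=K(q)$. For a suitable $r=r(q)$, the right-hand side of \eqref{4.1} is at most $\frac14M^2\mu(M)$. Since $|V(x_0)|^2=M^2\mu(M)$, it follows that
\[
\tfrac14M^2\mu(M)\le\frac1{|B_r|}\int_{B_r(x_0)}|V|^2dx\le C\mu(M)\|D\|_{L^2}^2.
\]
By Poincar\'e's inequality and \eqref{4.7}, $M\le C_0N/\mu(0)=M_0$.

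\textbf{Step 2: A Caccioppoli inequality.} From here on the constants may depend on $\mu(M_0)/\mu(0)$. Consider concentric balls $B_R\subset B_{2R}$ with $R\le1$, and a standard cut-off function $\chi$ between them. After subtracting a rigid motion, $\|\nabla u\|_{L^2(B_{2R})}\le C\|D\|_{L^2(B_{2R})}$. Testing \eqref{1.6} with $-\partial_k(\chi^2\partial_ku)$ and summing over $k$, we obtain
\[
\int\chi^2\nabla S:\nabla D=\int\partial_ku\cdot\big(\partial_kP\,\nabla\chi^2-\partial_kS\,\nabla\chi^2\big)-\int F\cdot\partial_k(\chi^2\partial_ku).
\]
Here $\nabla P=\divv S+F$, $|\nabla S|\le C\mu(0)|\nabla D|$ and $|\nabla^2u|\le3|\nabla D|$. Young's inequality gives
\begin{equation}\label{4.8}
\int_{B_R}|\nabla D|^2dx\le\frac C{R^2}\int_{B_{2R}}|D|^2dx+\frac C{\mu(0)^2}\int_{B_{2R}}|F|^2dx.
\end{equation}

\textbf{Step 3: H\"older continuity.} Fix $y\in\T^3$. Let $0<\theta\le\frac1{24}$, to be chosen below, and define $\beta\in(0,\alpha)$ by $\theta^\beta=0.995$. Put $R_k=\theta^k$ and $M_k=R_k^\beta M_0$. Call $k$ \emph{good} if $|D|\le M_k$ on $B_{3R_k}(y)$. The index $0$ is good.

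Suppose that $k$ is good and $k+1$ is not. Let $B'=B_{3R_{k+1}}(y)$ and
\[
G=\{x\in B':|D(x)|\ge0.99M_k\}.
\]
We have $R_k^{1-3/q}N\le M_k\mu(0)$. Together with \eqref{4.8}, this shows that Proposition \ref{prop4.1} applies at every point of $G$, with $R=R_k$, $M=M_k$ and a constant $K$ independent of $k$ and $\theta$. For $x,x'\in G$ we have $d:=|x-x'|\le6\theta R_k\le R_k/4$. Using \eqref{4.1} on the balls $B_d(x)\subset B_{2d}(x')$, and then \eqref{2.2}, we get
\begin{equation}\label{4.9}
|D(x)-D(x')|\le C_1M_k\Big(\frac{|x-x'|}{R_k}\Big)^\alpha,\qquad x,x'\in G,
\end{equation}
with $C_1$ independent of $k$ and $\theta$. Choose $\theta$ so that $C_1(6\theta)^\alpha\le0.005$.

Since $k+1$ is not good, $G$ contains a point where $|D|>0.995M_k$. By \eqref{4.9}, $|D|>0.99M_k$ on all of $G$. So $G$ is both open and relatively closed in $B'$, which means that $G=B'$. Therefore
\[
|D(x)-D(y)|\le C_1M_0|x-y|^\beta\qquad\text{for }x\in B'.
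\]

If $j$ is good and $3R_{j+1}\le|x-y|<3R_j$, then $|D(x)-D(y)|\le2M_j\le CM_0|x-y|^\beta$. Either all indices are good, or we apply the preceding argument to the first one that is not. In both cases $|D(x)-D(y)|\le CM_0|x-y|^\beta$ on $B_3(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stationary}]
Let first $\mu$ and $F$ be smooth. Consider the set of $\kappa\in[0,1]$ for which \eqref{1.6} with force $\kappa F$ has a smooth solution. It contains $0$. It is open by the implicit function theorem and elliptic regularity, because the linearized problem is a coercive Stokes system with smooth coefficients. To see that it is closed, differentiate \eqref{1.6} $k$ times and test with the same derivative of $u$. Proposition \ref{prop4.2} and Lemma \ref{lemma3.1} give
\[
\|D\|_{H^k}\le C\|D\|_{H^{k-\beta/k}}+C\|F\|_{H^{k-1}},
\]
which bounds all Sobolev norms by interpolation. Hence a smooth solution exists for $\kappa=1$.

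In general we mollify $F$ and use the laws \eqref{2.1}. The corresponding solutions obey \eqref{1.7} uniformly, so a subsequence converges in $C^1$ to a weak solution satisfying \eqref{1.7}. Since $\Phi$ is doubling, mollifications converge in the Orlicz space defined by $\Phi$. The difference of two weak solutions is thus an admissible test function, and uniqueness follows from the strict monotonicity of $S$.
\end{proof}

\section{Global existence for large data}
To apply Theorem \ref{stationary} at each time, we need $\partial_tu\in L^\infty_t(L^q)$ for some $q>\frac{150}{47}$. The classical estimates give only $q=2$. The missing integrability is obtained in Step 2 below.

\begin{proof}[Proof of Theorem \ref{global}]
In the first three steps $\mu$ is smooth and $u$ is the solution of Proposition \ref{prop3.2}. Fix a finite $T\le T^*$ and $0<\sigma_0<\min\{1,T\}$, and write $w=\partial_tu$. Constants may depend on $T$, $\sigma_0$ and the data. They depend on the law only through $\underline\mu$ and an upper bound for $\mu(1)$; note that $\mu(s)\le\mu(1)(1+s)^{1/2}$.

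\textbf{Step 1: Energy estimates.} These are known \cite{MNR, BBN}, and we recall them in the form needed. Put $p_0=\frac{11}5$. Testing \eqref{1.1} with $u$, and using \eqref{1.5} and Korn's inequality, we bound $\int_0^T\|\nabla u\|_{L^{p_0}}^{p_0}dt$. Testing with $-\Delta u$ gives
\[
\frac12\frac d{dt}\|\nabla u\|_{L^2}^2+\int\nabla S:\nabla D\,dx\le\|\nabla u\|_{L^3}^3+C\|\nabla u\|_{L^2}.
\]
Sobolev's inequality for $|D|^{p_0/2}$, Korn's inequality and H\"older's inequality yield
\begin{align*}
\|\nabla u\|_{L^{3p_0}}^{p_0}&\le C\int\nabla S:\nabla D\,dx+C\|\nabla u\|_{L^{p_0}}^{p_0},\\
\|\nabla u\|_{L^3}^3&\le\big(\|\nabla u\|_{L^2}^2\|\nabla u\|_{L^{p_0}}^{p_0}\big)^{\frac25}\big(\|\nabla u\|_{L^{3p_0}}^{p_0}\big)^{\frac35}.
\end{align*}
By the inequalities of Young and Gronwall, $\|\nabla u\|_{L^2}\le C$ on $[0,T)$.

Let $h=f-u\cdot\nabla u$. Differentiating \eqref{1.1} in time, we get
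\begin{equation}\label{5.1}
\partial_tw-\divv\partial_tS+\nabla\partial_tP=\partial_th=\partial_tf-\divv(u\otimes w+w\otimes u).
\end{equation}
We test with $w$ and argue as in \eqref{3.2}. Since $\|w(0)\|_{L^2}\le C$, this gives
\begin{equation}\label{5.2}
\sup_{t<T}\|w\|_{L^2}^2+\int_0^T\!\!\int\partial_tS:\partial_tD\,dx\,dt\le C.
\end{equation}
Next we use \eqref{4.7} with $F=h-w$. As $\|u\cdot\nabla u\|_{L^2}\le C\|\nabla u\|_{L^2}^{3/2}\|u\|_{H^2}^{1/2}$, this bounds $u$ in $H^2$, and hence in $W^{1,6}\cap L^\infty$. Consequently
\begin{equation}\label{5.3}
\sup_{t<T}\big(\|u\|_{H^2}+\|h\|_{L^6}+\|\partial_th\|_{H^{-1}}\big)\le C.
\end{equation}

\textbf{Step 2: Freezing in time.} We claim that for $0<\gamma<\frac9{16}$,
\begin{equation}\label{5.4}
\sup_{\sigma_0\le t_0<T}\|w(t_0)\|_{H^\gamma}\le C.
\end{equation}
Fix $t_0$. For $0\le\sigma\le\sigma_0$ define
\[
\mathcal A(\sigma)=\int(\partial_tS:\partial_tD)(t_0-\sigma)\,dx,\qquad \mathcal B(\sigma)=\int\Phi\big(D(t_0-\sigma)\,\big|\,D(t_0)\big)\,dx,
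\]
and let $J=\int_0^{\sigma_0}\sigma^{-\gamma}\mathcal A\,d\sigma<\infty$. Then $\|\nabla w(t_0-\sigma)\|_{L^2}^2\le C\mathcal A(\sigma)$, and
\[
\mathcal B'(\sigma)=\int\big(S(t_0)-S(t_0-\sigma)\big):\partial_tD(t_0-\sigma)\,dx.
\]
For fixed $\sigma$, test \eqref{5.1} with $w(t)-w(t_0-\sigma)$ and integrate over $t_0-\sigma<t<t_0$. In the viscous term, the time-independent part of the test function produces exactly $-\mathcal B'(\sigma)$. With \eqref{5.3} we obtain
\begin{equation}\label{5.5}
\frac12\|w(t_0)-w(t_0-\sigma)\|_{L^2}^2+\int_0^\sigma\mathcal A\le\mathcal B'(\sigma)+C\int_0^\sigma\sqrt{\mathcal A}+C\sigma\sqrt{\mathcal A(\sigma)}.
\end{equation}

Multiply \eqref{5.5} by $\sigma^{-1-\gamma}$ and integrate over $(0,\sigma_0)$. By Fubini's theorem and \eqref{5.2}, the second term on the left contributes at least $J/\gamma-C$. The last two terms contribute at most $C\int_0^{\sigma_0}\sigma^{-\gamma}\sqrt{\mathcal A}\,d\sigma\le C\sqrt J$.

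In the remaining term we integrate by parts. We have $\mathcal B(\sigma)=O(\sigma^2)$ as $\sigma\to0$, and $\mathcal B(\sigma_0)\le C$ by Lemma \ref{lemma2.1} and \eqref{5.2}. Then \eqref{2.3}, Hardy's inequality and \eqref{2.2} give
\begin{align*}
\int_0^{\sigma_0}\frac{\mathcal B'(\sigma)}{\sigma^{1+\gamma}}\,d\sigma
&\le C+\frac23(1+\gamma)\int_0^{\sigma_0}\frac{\|V(t_0-\sigma)-V(t_0)\|_{L^2}^2}{\sigma^{2+\gamma}}\,d\sigma\\
&\le C+\frac23\cdot\frac4{1+\gamma}\int_0^{\sigma_0}\frac{\|\partial_tV(t_0-\sigma)\|_{L^2}^2}{\sigma^{\gamma}}\,d\sigma
\le C+\frac{25}{9(1+\gamma)}J.
\end{align*}
The inequality $\frac{25}{9(1+\gamma)}<\frac1\gamma$ is equivalent to $\gamma<\frac9{16}$. So $J$ can be absorbed, and
\begin{equation}\label{5.6}
\int_0^{\sigma_0}\Big(\frac{\|w(t_0)-w(t_0-\sigma)\|_{L^2}^2}{\sigma^{1+\gamma}}+\frac{\|\nabla w(t_0-\sigma)\|_{L^2}^2}{\sigma^\gamma}\Big)d\sigma\le C.
\end{equation}

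For $k\in\mathbb Z^3\setminus\{0\}$ and $\sigma\le\sigma_0|k|^{-2}$, the Fourier coefficients of $w$ satisfy
\[
\frac{|k|^2|\hat w_k(t_0)|^2}{2\sigma^\gamma}\le\frac{|\hat w_k(t_0)-\hat w_k(t_0-\sigma)|^2}{\sigma^{1+\gamma}}+\frac{|k|^2|\hat w_k(t_0-\sigma)|^2}{\sigma^\gamma}.
\]
The integral of the left-hand side over these $\sigma$ is a fixed multiple of $|k|^{2\gamma}|\hat w_k(t_0)|^2$. Summing over $k$ and using \eqref{5.6}, we arrive at \eqref{5.4}.

\textbf{Step 3: Continuation.} Choose $\gamma\in(\frac{14}{25},\frac9{16})$. Then $H^\gamma\hookrightarrow L^q$ with $q=\frac6{3-2\gamma}\in(\frac{150}{47},\frac{16}5)$. At each time $t\in[\sigma_0,T)$, the velocity solves \eqref{1.6} with $F=h-w$. By \eqref{5.3} and \eqref{5.4}, this force is bounded in $L^q$. Proposition \ref{prop4.2} provides $\beta>0$ such that
\begin{equation}\label{5.7}
\sup_{\sigma_0\le t<T}\|\D(u)(t)\|_{C^\beta}\le C.
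\end{equation}
If $T^*$ were finite, the choice $T=T^*$ would contradict Proposition \ref{prop3.2}. Thus $u$ is global and smooth. So is $P$, since $\Delta P=\divv(h+\divv S)$.

\textbf{Step 4: General laws.} Let $u_\epsilon$ be the global smooth solutions for the laws \eqref{2.1}. The bounds \eqref{5.2}, \eqref{5.3} and \eqref{5.7}, as well as $\beta$, are uniform in $\epsilon$. Hence a subsequence converges in $C([0,T];W^{1,3})$ for every $T$. Since $\mu_\epsilon(s)s\le C(1+s)^{3/2}$, the stresses converge in $L^2$. The limit $u$ is a global strong solution, and it is unique by \eqref{3.2}. It is bounded in $C^{1,\beta}(\T^3)$ on $[\sigma_0,T]$ and Lipschitz in time with values in $L^2$. By interpolation, $\nabla u$ is H\"older continuous on $\T^3\times[\sigma_0,T]$.
\end{proof}

\section{Appendix: Proof of Theorem \ref{thm2.2}}
Without the weight, the left-hand side of \eqref{2.5} would vanish for decaying fields. We show that a form of this orthogonality survives within groups of at most three degrees of spherical harmonics, and then compute what is lost in each group.

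\medskip
\noindent\textit{(a) Reduction to homogeneous fields.}
For $s=\alpha+i\eta$, $\eta\in\R$, and $e\in\mathbb S^2$, consider the Mellin transform
\[
\tilde Z(s,e)=\int_0^\infty r^{-s}Z(re)\,\frac{dr}r.
\]
It converges absolutely because $|Z(x)|\le C\min\{|x|,1\}$, and the same is true for $\tilde\Sigma$. We may assume that the right-hand side of \eqref{2.5} is finite. Then $\tilde X_1$ and $\tilde X_2$ are defined for a.e.\ $\eta$ by Plancherel's theorem in the variable $\log r$.

The hypotheses imply
\begin{equation}\label{6.1}
\Delta Z=2\D(\divv Z),\qquad\divv\divv Z=0,\qquad\curl\divv\Sigma=0.
\end{equation}
These equations are invariant under dilations. They therefore hold, in the sense of distributions, for the homogeneous fields
\[
|x|^s\tilde Z\Big(s,\frac x{|x|}\Big)=\int_0^\infty\rho^{-s}Z(\rho x)\frac{d\rho}\rho\qquad\text{and}\qquad|x|^s\tilde\Sigma\Big(s,\frac x{|x|}\Big).
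\]

They are also invariant under the action $Z\mapsto QZ(Q^T\cdot)Q^T$ of $Q\in O(3)$. Decompose the complexified space $L^2(\mathbb S^2;\M)$ into the isotypic components $W$ of this action. The projection onto $W$ is an average of the action against a character, so it preserves \eqref{6.1}.

Let $\mathcal H_L$ be the space of spherical harmonics of degree $L$. The space $\M$ carries the representation of spin $2$. By the Clebsch--Gordan rule, $\mathcal H_L\otimes\M$ contains only spins $j$ with $|j-L|\le2$, and $-\mathrm{Id}$ acts on it as $(-1)^L$. Thus each $W$ is the orthogonal sum of the spaces $W_L=W\cap(\mathcal H_L\otimes\M)$ with
\[
L\in\{L_*,\,L_*+2,\,L_*+4\},
\]
where $L_*$ is the least degree occurring in $W$.

Denote by $Z_{W,L}$ the component of $\tilde Z(s,\cdot)$ in $W_L$, and similarly for the other fields. Put $\lambda_L=L(L+1)$ and $n_L=|s|^2+\lambda_L$. Plancherel's theorem gives
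\begin{equation}\label{6.2}
\begin{gathered}
2\pi\int\nabla\Sigma:\nabla Z\ \omega\,dx=\int_\R\sum_{W,L}n_L\operatorname{Re}\langle\Sigma_{W,L},Z_{W,L}\rangle\,d\eta,\\
2\pi\|\nabla_\tau X\|_\omega^2=\int_\R\sum_{W,L}\lambda_L|X_{W,L}|^2d\eta,\qquad
2\pi\Big\|\frac X{|x|}\Big\|_\omega^2=\int_\R\sum_{W,L}|X_{W,L}|^2d\eta,
\end{gathered}
\end{equation}
where products and norms of components are those of $L^2(\mathbb S^2)$. It suffices to prove the inequality for fixed $\eta$ and $W$, and we drop the index $W$.

\medskip
\noindent\textit{(b) An orthogonality relation.}
For $Y\in\mathcal H_L$, the Fourier transform of $|x|^sY(x/|x|)$ equals $c_L|\xi|^{-3-s}Y(\xi/|\xi|)$ on $\xi\ne0$, where
\[
c_L=(-i)^L2^{s+3}\pi^{\frac32}\,\frac{\Gamma\big(\frac{L+3+s}2\big)}{\Gamma\big(\frac{L-s}2\big)}.
\]
This is \cite[Chapter IV, Theorem 4.1]{SW}, continued analytically from $-3<\operatorname{Re}s<0$. For $\operatorname{Re}s=\alpha$ we have $c_L\ne0$ and $|c_{L+2}/c_L|=|L+3+s|/|L-s|$.

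Let $\hat Z=\sum_Lc_LZ_L$ and $\hat\Sigma=\sum_Lc_L\Sigma_L$. On the sphere $|\xi|=1$, \eqref{6.1} becomes
\[
\hat Z=\xi\otimes\hat Z\xi+\hat Z\xi\otimes\xi,\qquad\xi\cdot\hat Z\xi=0,\qquad\xi\times\hat\Sigma\xi=0.
\]
Hence $\hat\Sigma:\overline{\hat Z}=2\,\hat\Sigma\xi\cdot\overline{\hat Z\xi}=0$. Integration over the sphere gives $\sum_L|c_L|^2\langle\Sigma_L,Z_L\rangle=0$. With $m_L=|c_L|^2/n_L$, it follows that
\begin{equation}\label{6.3}
\sum_Ln_L\langle\Sigma_L,Z_L\rangle=-\sum_La_L\langle\Sigma_L,Z_L\rangle,\qquad a_L:=n_L\Big(\frac{m_L}{m_{L_*}}-1\Big).
\end{equation}

\medskip
\noindent\textit{(c) Size of the coefficients.}
Clearly $a_L=0$ if $L=L_*$, and in particular if $L\le1$. We claim that for $L\ge2$,
\begin{equation}\label{6.4}
a_L\ge0,\qquad a_L^2\Big(\frac3{4\lambda_L}+\frac1{170}\Big)\le4a_L+\frac{\lambda_L}8.
\end{equation}
Since $1+2\alpha=1.12$, a direct computation shows that
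\begin{equation}\label{6.5}
\frac{m_{L+2}}{m_L}=\Big(1+\frac{1.12\,(L+3)}{\eta^2+\alpha^2+\lambda_{L+2}}\Big)\Big(1+\frac{1.12\,L}{\eta^2+(L-\alpha)^2}\Big).
\end{equation}
So $a_L\ge0$, and $a_L$ is largest when $L_*$ is as small as possible.

Moreover, $m_L/m_{L_*}$ is a product of at most four factors $1+b_i/(\eta^2+d_i)$, with $b_i\ge0$ and $0<d_i\le\alpha^2+\lambda_L$. Each quotient $n_L/(\eta^2+d_i)$ is nonincreasing in $\eta^2$. Expanding the product, we see that the same holds for $a_L$. An upper bound for $a_L$ at $\eta=0$ is therefore valid for all $\eta$. At $\eta=0$, \eqref{6.5} gives the following upper bounds.
\[
\begin{array}{c|cccccc}
L&2&3&4&5&6&7\\\hline
m_L/m_{L-2}&1.560&3.114&2.042&1.700&1.530&1.427\\
a_L&4&26&44&129&90&80
\end{array}
\]
In these six cases $a_L\le129$ and $a_L\le4.3\lambda_L$. As $\frac34\cdot4.3+\frac{129}{170}<4$, \eqref{6.4} follows.

Let now $L\ge8$. Each of the four factors is at most $1+y$, where $y=1.12/(L-4.12)$, and
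\[
(1+y)^4-1\le\frac{4y}{1-\frac32y}=\frac{4.48}{L-5.8}.
\]
Thus $r:=a_L/\lambda_L$ satisfies $r\le4.5/(L-6)$. In particular $r\le\frac94$, and $r\sqrt{\lambda_L}\le r(L+\frac12)\le4.5+6.5r$. Therefore
\[
\frac34r^2+\frac{r^2\lambda_L}{170}\le r^2+0.35r+\frac18\le4r+\frac18,
\]
which is \eqref{6.4} divided by $\lambda_L$.

\medskip
\noindent\textit{(d) Conclusion.}
Let $L\ge2$ and $X_L=Z_L-\Sigma_L=X_{1,L}+X_{2,L}$. By Young's inequality,
\[
-a_L\operatorname{Re}\langle\Sigma_L,Z_L\rangle\le a_L|\Sigma_L||X_L|-a_L|\Sigma_L|^2\le\frac{\lambda_L}{32}|\Sigma_L|^2+\frac{a_L^2}{4a_L+\lambda_L/8}|X_L|^2.
\]
By the Cauchy--Schwarz inequality,
\[
|X_L|^2\le\Big(\frac3{4\lambda_L}+\frac1{170}\Big)\Big(\frac43\lambda_L|X_{1,L}|^2+170|X_{2,L}|^2\Big).
\]
Combining these two estimates with \eqref{6.3} and \eqref{6.4}, we get
\[
\sum_Ln_L\operatorname{Re}\langle\Sigma_L,Z_L\rangle\le\sum_L\Big(\frac43\lambda_L|X_{1,L}|^2+\frac{\lambda_L}{32}|\Sigma_L|^2+170|X_{2,L}|^2\Big).
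\]
We sum over $W$ and integrate in $\eta$. In view of \eqref{6.2}, the result is \eqref{2.5}. \qed

\end{document}
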